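\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eo}{e_{\mathrm{orb}}}

\begin{document}
\title[Average local bounds for Alexander invariants]{Average local bounds for Alexander invariants of hypersurface complements}
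\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32S20, 14H50; Secondary 14F35, 14C30, 32S55.}
\keywords{plane curve complement, twisted Alexander polynomial, unitary local system, characteristic variety, orbifold Euler number}

\begin{abstract}
We bound the first cohomology of a plane curve complement, with coefficients in a unitary local system having no invariants under the meridians, by an absolute constant times an average of the corresponding local groups. The degree, the singularities and the rank of the local system are arbitrary. It follows that, apart from the trivial factors, the degree of the Alexander polynomial is at most a constant times the largest Milnor number. We obtain similar results for twisted Alexander polynomials, and for the characteristic varieties of any depth of a hypersurface complement. The proof combines the Hodge--Riemann relations for the endomorphisms of the local system with the orbifold Bogomolov--Miyaoka--Yau inequality.
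\end{abstract}

\maketitle

\section{Introduction}

The singularities of a hypersurface control the Alexander invariants of its complement through divisibility theorems. These go back to Libgober \cite{Li1}, and they have been extended to characteristic varieties, to non-isolated singularities and to twisted coefficients, see \cite{Li2}, \cite{Max}, \cite{DM}, \cite{CF}, \cite{Li3}, \cite{MW}. Such theorems either locate the support of a global invariant, or bound its size by the {\it sum} of the local contributions. The known examples are much smaller than this sum. Already for curves of degree $d$ with nodes and cusps, the bounds of \cite{CL} and \cite{K} on the multiplicity of a root of the Alexander polynomial are linear in $d$, while the largest multiplicity found is $4$. The question of a bound independent of $d$ is discussed in \cite{Li4}.

We show that in the first cohomology the sum can be replaced by an {\it average}, whatever the singularities are. Let $C\subset\PP^2$ be a reduced curve of degree $d$, with complement $\U$. At a singular point $p$, let $\U_p$ be the local complement, $\mu_p$ the Milnor number and $m_p$ the multiplicity. Let $\LL$ be a local system on $\U$ for which no meridian of $C$ has the eigenvalue $1$. Our main result (Theorems \ref{main} and \ref{rankone}) says that if $\LL$ is unitary of any rank, or arbitrary of rank one, then
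\begin{equation}\label{intro}
\dim H^1(\U,\LL)\ \le\ 1152\sum_{p\in\Sing C}\frac{\mu_p+m_p-1}{d^2}\,\dim H^1(\U_p,\LL).
\end{equation}
The weights on the right add up to less than $1$. Hence a fixed fraction of the global dimension is always attained at a single singular point.

In section \S2 we fix the notation, prove a local estimate and recall the Hodge theory of unitary local systems.

In section \S3 we prove an inequality which says that a large group $H^1(\U,\LL)$ forces $C$ to be almost as singular as the Pl\"ucker formula permits, see Theorem \ref{basic}. It is sharp in every rank. Its source is Proposition \ref{trace}, which applies the Hodge--Riemann relations with coefficients in $\End\LL$. The closest earlier work is that of Xie, Yu and Zheng \cite{XYZ}. They apply the Hodge index theorem to the class of $\sqrt{-1}\,\omega\wedge\bar\omega$, for a single $1$-form $\omega$ on a cyclic cover, and combine it with Hirzebruch's inequality to get vanishing theorems for line arrangements. For earlier vanishing results in terms of the number of singular points see \cite[\S4]{Li2}. Our use of traces is analogous to Welch's bound for systems of vectors \cite{W}, and our treatment of the singular points uses the tree of Puiseux roots of Kuo and Lu \cite{KL}.

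In section \S4 we play this inequality against Langer's form of the Bogomolov--Miyaoka--Yau inequality \cite{La}, on a blow-up of the plane that depends on $\LL$. This gives \eqref{intro}.

The last section contains the applications. If $C$ has $s$ components, then its Alexander polynomial satisfies
$$\deg\Delta_C\le s-1+1152\max_p\mu_p ,$$
and it divides $(t-1)^{s-1}$ times the $68$-th power of the {\it least common multiple} of the local Alexander polynomials, see Corollary \ref{classical}. In particular, up to powers of $t-1$, the curves with singularities in any given finite list have only finitely many Alexander polynomials. Corollary \ref{twisted} treats twisted Alexander polynomials, and Corollary \ref{charvar} treats hypersurfaces of any dimension. We end with examples. They show that the linear dependence on the local invariants is optimal, and that there is no analogue of \eqref{intro} for $H^2$.

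All local systems are complex and of finite rank. We have not tried to optimize the constants.

\section{Twisted Cohomology of Curve Complements}

\subsection{Definitions}
Let $p$ be a point of a reduced curve on a smooth surface. We set
$$\kappa_p=\mu_p+m_p-1 .$$
If $f(x,y)=0$ is a local equation and $x=0$ is transversal to all the branches, then $\kappa_p$ is the intersection multiplicity of $f$ and $\partial f/\partial y$, by Teissier's lemma \cite{Te}. The number $b_p$ of branches is at most $m_p$, and $2\delta_p=\mu_p+b_p-1$. Hence
\begin{equation}\label{delta}
\kappa_p\ \ge\ 2\delta_p=\sum m(m-1)\ \ge\ m_p(m_p-1),
\end{equation}
where $m$ runs over the multiplicities of the curve at $p$ and at its infinitely near points.

From now on $C\subset \PP^2$ is a reduced curve of degree $d$, and $\U=\PP^2\setminus C$. For $p\in C$, we denote by $\U_p$ the intersection of $\U$ with a small ball at $p$. Intersecting $C$ with a general polar curve gives $\sum\kappa_p\le d(d-1)$. So the {\it weights} $w_p=\kappa_p/d^2$ satisfy
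\begin{equation}\label{weights}
\sum_{p\in\Sing C} w_p<1 .
\end{equation}

\begin{defn}
A local system $\LL$ on $\U$ is {\it totally ramified} if, for each irreducible component of $C$, the monodromy along its meridian does not have the eigenvalue $1$.
\end{defn}

For a local system $\LL$ of rank $r$ we write
$$h(\LL)=\dim H^1(\U,\LL),\qquad h_p(\LL)=\dim H^1(\U_p,\LL).$$
It is convenient to normalize these numbers by setting $Q=h(\LL)/r$ and $Q_p=h_p(\LL)/r$. We also use the increasing concave function
$$\varphi(x)=\frac{x}{1+x},\qquad x\ge0 .$$

\subsection{Local Estimates}

\begin{lemma}\label{fibre}
Let $W$ be a fiber bundle over a circle or a punctured disc, whose fiber $\Phi$ is a disc with $n\ge1$ points removed. If $\LL$ is a local system of rank $r$ on $W$ with $H^0(\Phi,\LL)=0$, then $\dim H^1(W,\LL)\le r(n-1)$.
\end{lemma}

\begin{proof}
The Wang sequence embeds $H^1(W,\LL)$ in $H^1(\Phi,\LL)$, which has dimension $-r\chi(\Phi)$.
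\end{proof}

\begin{lemma}\label{local}
Let $\LL$ be unitary and totally ramified. If $p$ is a smooth point of $C$, then $Q_p=0$. If $p$ is singular, then at least one of the following holds.

\noindent (i) $Q_p\le m_p-2$;

\noindent (ii) $\kappa_p\ge m_p^2$;

\noindent (iii) $p$ is an ordinary cusp.
\end{lemma}

\begin{proof}
At a smooth point, $\pi_1(\U_p)$ is generated by a meridian, and the claim is clear. Let $m=m_p\ge2$.

Suppose first that $C$ has at least two tangent lines at $p$. Let $y=0$ be one of them, and let $c>0$ be smaller than the absolute values of the slopes of the others. For small $\epsilon$, the space $\U_p$ is homotopy equivalent to the complement of $C$ in the boundary of the polydisc $\{|x|\le\epsilon,\ |y|\le c\epsilon\}$. This boundary is the union of two solid tori, glued along a torus $T$ disjoint from $C$. The curve meets the solid tori in closed braids with $m_1\ge1$ and $m_2\ge1$ strands, where $m_1+m_2=m$. Let $N_1$ and $N_2$ be the exteriors of these braids. Then $H^0(N_i,\LL)=0$, and $\dim H^1(N_i,\LL)\le r(m_i-1)$ by Lemma \ref{fibre}. The Mayer--Vietoris sequence reads
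$$0\to H^0(T,\LL)\to H^1(\U_p,\LL)\to H^1(N_1,\LL)\oplus H^1(N_2,\LL)\to H^1(T,\LL).$$
A unitary local system on a torus is a sum of characters. So if $\tau=\dim H^0(T,\LL)$, then $\dim H^1(T,\LL)=2\tau$. The other boundary tori of $N_1$ contain meridians, hence they have no cohomology with coefficients in $\LL$. By Poincar\'e duality for unitary coefficients, the image of $H^1(N_1,\LL)$ in $H^1(\partial N_1,\LL)=H^1(T,\LL)$ has dimension $\tau$. Therefore $h_p(\LL)\le \tau+r(m-2)-\tau$, which is (i).

Suppose now that there is a single tangent line. After one blow-up the strict transform has a single point over $p$, with Milnor number $\mu'$ say. The formula for $\delta_p$ gives $\mu_p=m(m-1)+\mu'$, that is $\kappa_p=m^2-1+\mu'$. If $\mu'\geq 1$ we get (ii). If $\mu'=0$, the link of $p$ is the torus knot of type $(m,m+1)$. Its group has two generators and $H^0(\U_p,\LL)=0$, so $h_p(\LL)\le 2r-r$. This gives (i) if $m\ge3$, and for $m=2$ we are in case (iii).
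\end{proof}

\subsection{Hodge Theory of Unitary Local Systems}\label{hodge}
Let $S\to\PP^2$ be a composition of blow-ups over $\Sing C$ such that the preimage $D$ of $C$ is a simple normal crossing divisor. Let $j:\U\to S$ be the inclusion.

We use the following results of Timmerscheidt \cite{T1}, \cite{T2}; compare also \cite{CKS}. Let $\MM$ be a unitary local system on $\U$. The groups $H^k(S,j_*\MM)$ are computed by the $L^2$ harmonic forms for a complete K\"ahler metric of Poincar\'e type on $\U$. They carry Hodge decompositions, which conjugation exchanges with those for $\overline{\MM}$. The hard Lefschetz theorem and the Hodge--Riemann relations hold for them. The same is true on a curve in place of $S$.

The Hodge filtration comes from the filtration by the degree of forms on a holomorphic resolution of $j_*\MM$, which has the following local description. Near a point of $D$, the system $\MM$ is a sum of rank one systems, with exponents $a_i\in[0,1)$ along the branches $z_i=0$ of $D$. For each summand, the resolution consists of the forms $\prod z_i^{a_i}\cdot\omega$, where $\omega$ has logarithmic poles along the branches with $a_i\neq0$ and no other poles. These complexes are stable under products and under restriction to a smooth curve transversal to $D$. Hence the Hodge decompositions are compatible with cup products and with such restrictions.

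The next lemma is a twisted version of an argument of Mumford \cite{Mu}.

\begin{lemma}\label{pure}
If $\LL$ is unitary and totally ramified, then the restriction map $H^1(S,j_*\LL)\to H^1(\U,\LL)$ is an isomorphism.
\end{lemma}

\begin{proof}
By the Leray spectral sequence, it is enough to show that any class $\eta\in H^1(\U,\LL)$ has zero image in $H^0(S,R^1j_*\LL)$. For a component $D_i$ of $D$, let $N_i\subset\U$ be the normal circle bundle over the complement in $D_i$ of small discs at the crossing points. Let $\gamma_i$ be its fiber. Orthogonal projection identifies $H^1(\gamma_i,\LL)$ with the space of $\gamma_i$-invariant vectors. So the restrictions of $\eta$ to the fibers define a flat section $s_i$ of $\LL$ on $N_i$. It vanishes unless $D_i$ is exceptional.

Let $D_i$ be exceptional. The scalar class $\langle\eta,s_i\rangle\in H^1(N_i,\C)$ takes the value $|s_i|^2$ on $\gamma_i$. On the meridian $\gamma_l$ of a component $D_l$ at a crossing point with $D_i$, it takes the value $\langle s_l,s_i\rangle$. In $H_1(N_i)$ one has the relation $(D_i^2)\gamma_i+\sum\gamma_l=0$, the sum being over the crossing points. It follows that
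$$(D_i^2)\,|s_i|^2+\sum_{l\ne i}(D_i\cdot D_l)\,|s_i||s_l|\ge0 .$$
Summing over $i$ we get $(\sum|s_i|D_i)^2\ge0$. The exceptional curves have a negative definite intersection matrix, so all the $s_i$ vanish. At a crossing point the stalk of $R^1j_*\LL$ is the space of homomorphisms from $\Z^2$ to the invariant vectors, and its elements are detected on the two meridians. This completes the proof.
\end{proof}

\section{An Inequality via the Hodge--Riemann Relations}

In this section $\LL$ is an {\it irreducible}, unitary, totally ramified local system of rank $r$, and $q=h(\LL)$. We identify $H^1(\U,\LL)$ with $H^1(S,j_*\LL)=H^{1,0}\oplus H^{0,1}$. Let $J$ be the operator equal to $1$ on $H^{1,0}$ and to $-1$ on $H^{0,1}$. The cup product and the Hermitian metric of $\LL$ give a sesquilinear map
$$\theta(\eta,\eta')=\sqrt{-1}\,\langle J\eta\cup\eta'\rangle\in H^2(S,\C).$$
Since $S$ is rational, $H^2(S,\C)$ has type $(1,1)$. Thus $H^{1,0}$ and $H^{0,1}$ are orthogonal for $\theta$, and $\overline{\theta(\eta,\eta')}=\theta(\eta',\eta)$. So any divisor $G$ on $S$ defines a Hermitian form $\theta\cdot G$ on $H^1(\U,\LL)$. Let $\Lambda$ be the pull-back of the class of a line.

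\begin{lemma}\label{forms}
\noindent (i) The form $B_0=\theta\cdot\Lambda$ is positive definite.

\noindent (ii) If $G$ is the strict transform of a component of $C$, then $\theta\cdot G=0$.

\noindent (iii) Let $g:Z\to S$ be a morphism from a smooth projective surface, and let $G$ be a divisor on $Z$ with support in an analytic open set $W$. Let $W^\circ\subset W$ be the complement of a curve, with $g(W^\circ)\subset \U$. Then the rank of the form $g^*\theta\cdot G$ is at most the rank of the map $H^1(\U,\LL)\to H^1(W^\circ,g^*\LL)$.
\end{lemma}

\begin{proof}
For a general line $\ell$, the map $\pi_1(\ell\cap\U)\to\pi_1(\U)$ is onto. So the restriction to $\ell$ is injective on $H^1$, and (i) follows from the Hodge--Riemann relations on $\ell$. Claim (ii) holds since all the stalks of $j_*\LL$ along $G$ are zero.

For (iii), let $j':W^\circ\to W$ be the inclusion. The class $g^*\theta(\eta,\eta')|_W$ is a cup product of classes in $H^1(W,j'_*g^*\LL)$, and this group injects into $H^1(W^\circ,g^*\LL)$. So if $\eta'$ vanishes on $W^\circ$, then $g^*\theta(\eta,\eta')\cdot G=0$ for all $\eta$.
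\end{proof}

Choose a $B_0$-orthonormal basis $\eta_1,\dots,\eta_q$ of $H^1(\U,\LL)$ formed by classes of pure type, and set $\theta_{uv}=\theta(\eta_u,\eta_v)$. We use this basis to regard Hermitian forms as Hermitian matrices.

\begin{prop}\label{trace}
One has
$$\Big(\sum_u\theta_{uu}\Big)^2+r\sum_{u,v}\theta_{uv}\cdot\theta_{vu}\ \ge\ 0 .$$
\end{prop}

\begin{proof}
Let $\eta_u^*\in H^1(S,j_*\LL^\vee)$ be the conjugate of $\eta_u$, where $\overline{\LL}$ is identified with $\LL^\vee$ by the metric. Consider the class
$$R=\sqrt{-1}\,\sum_u J\eta_u\cup\eta_u^*\ \in\ H^2(S,j_*\End\LL).$$
It has type $(1,1)$, and it is real for the real structure on $\End\LL$ given by the self-adjoint endomorphisms. Its trace is $\Theta=\sum\theta_{uu}$.

In the term $\tr(J\eta_u\cup\eta_u^*\cup J\eta_v\cup\eta_v^*)$ of $\tr(R\cup R)$, the class $\eta_u$ is contracted with $\eta_v^*$, and $\eta_v$ with $\eta_u^*$. Exchanging the degree one classes $\eta_u^*$ and $\eta_v^*$ changes the sign. Hence
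\begin{equation}\label{RR}
\int_S\tr(R\cup R)=-\sum_{u,v}\theta_{uv}\cdot\theta_{vu}.
\end{equation}

Write $R=r^{-1}\Theta\cdot\mathrm{Id}+R_0$, where $R_0$ has coefficients in the local system $\End_0\LL$ of traceless endomorphisms. By Schur's lemma $H^0(S,j_*\End_0\LL)=0$. By hard Lefschetz $H^4(S,j_*\End_0\LL)=0$, so $R_0$ is primitive. The form $\tr(AA')$ is positive definite on self-adjoint endomorphisms. So the Hodge--Riemann relations give $\int_S\tr(R_0\cup R_0)\le0$. Thus the left-hand side of \eqref{RR} is at most $\Theta^2/r$.
\end{proof}

We shall need the resulting numerical inequality on a blow-up of the plane. Let $\pi:Y\to\PP^2$ be a composition of $N\ge0$ blow-ups, each centered at a singular point of the strict transform of $C$. For $k=1,\dots,N$ we use the following notation:
\begin{itemize}
\item $m_k$ is the multiplicity of the strict transform at the $k$-th center;
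\item $E_k$ is the total transform in $Y$ of the $k$-th exceptional curve;
\item $Q_k=Q_p$, where $p\in\PP^2$ is the image of the $k$-th center.
\end{itemize}
Let $C'$ be the strict transform of $C$ in $Y$, let $F$ be the reduced exceptional divisor, and put $\Sigma=\Sing C'\cup(C'\cap F)$. For $p\in\Sigma$, the symbols $m_p$, $\mu_p$, $\kappa_p$ refer to the curve $C'$, and $\iota_p$ is the local intersection number of $C'$ and $F$. The points of $\Sigma\setminus F$ are identified with singular points of $C$.

\begin{thm}\label{basic}
With this notation one has
\begin{equation}\label{basiceq}
d^2\varphi(Q)\ \le\ \sum_{k=1}^N m_k^2\,\varphi(Q_k)+\sum_{p\in\Sigma}W_p ,
\end{equation}
where the numbers $W_p$ have the following properties.

\noindent (a) $W_p\le\kappa_p+\iota_p/2$.

\noindent (b) If $p\notin F$, then $W_p\le2\kappa_p\,\varphi(Q_p)$.

\noindent (c) If $p\notin F$ and $Q_p\le m_p-2$, then $W_p\le\kappa_p-1$.
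\end{thm}

\begin{proof}
\noindent {\it Step 1. A base change.}
Let $A$ be a very ample divisor on $Y$. Let $e$ be a large integer, divisible by the multiplicities of all the branches of $C'$ at the points of $\Sigma$. By Bertini's theorem there is a smooth irreducible curve $\Gamma\in|eA|$, not contained in $C'\cup F$, which passes through each point of $\Sigma$ and is transversal there to all the branches of $C'\cup F$. Let $Y_1\to Y$ be the cyclic cover of degree $e$ branched along $\Gamma$. It is a smooth projective surface. Let $C_1$ and $F_1$ be the pull-backs of $C'$ and $F$.

Let $p\in\Sigma$, and let $(x,y)$ be coordinates at $p$ with $\Gamma=\{x=0\}$. There is one point of $Y_1$ over $p$. It has coordinates $(t,y)$, with $x=t^e$. By Puiseux's theorem, near this point $C_1$ is a union of $m_p$ distinct graphs $y=\psi_i(t)$, with $\ord_t\psi_i\ge e$. Similarly $F_1$ is a union of at most two other graphs.

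We now blow up, as long as there is one, a point lying on the strict transforms of two of these graphs, at least one of which belongs to $C_1$. We do this over all $p\in\Sigma$ and call the result $Y_2$. For each center $z$ of this process, let $n_z\ge1$ and $f_z\ge0$ be the numbers of graphs of $C_1$ and of $F_1$ whose strict transforms pass through $z$. Let $G_z$ be the total transform of the exceptional curve of $z$.

At each stage the strict transforms are again graphs over the $t$-axis, in coordinates of the form $(t,y')$, and the exceptional locus near them is contained in $\{t=0\}$. Two graphs $y=\psi$ and $y=\psi'$, at least one of them in $C_1$, pass through exactly $\ord_t(\psi-\psi')$ common centers. Also $\sum_{i\ne i'}\ord_t(\psi_i-\psi_{i'})$ is $e$ times the intersection multiplicity of $C'$ with its polar curve. Therefore
\begin{equation}\label{tree}
\sum_{z\text{ over }p}n_z(n_z-1)=e\,\kappa_p,\qquad \sum_{z\text{ over }p}n_zf_z=e\,\iota_p .
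\end{equation}
Moreover, if $m_p\ge2$, there are at least $e$ centers over $p$ with $n_z=m_p$.

Define
$$Q_z=\min\{Q_{\pi(p)},\ n_z+f_z-1\},\qquad W_p=\frac1e\sum_{z\text{ over }p}n_z^2\,\varphi(Q_z).$$
For integers $n\ge1$ and $f\ge0$ one has
$$n^2\varphi(n+f-1)=n(n-1)+\frac{nf}{n+f}\le n(n-1)+\frac{nf}{2}.$$
So (a) follows from \eqref{tree}. If $p\notin F$, then $n_z\ge2$ and $n_z^2\le2n_z(n_z-1)$ for all $z$ over $p$, which gives (b). For (c), note that $m^2\varphi(m-2)\le m(m-1)-1$, and apply this to the $e$ centers with $n_z=m_p$.

\medskip

\noindent {\it Step 2. Hermitian forms and their ranks.}
Let $Z\to Y_2$ be a composition of blow-ups such that the rational map $Z\to S$ is a morphism. We pull back $\theta$ and all the divisors to $Z$, and we divide the intersection form of $Z$ by $e$. Let the index $\nu$ run over all the $k$ and all the $z$, and set
$$(D_\nu,n_\nu,c_\nu)=(E_k,m_k,1)\qquad\text{or}\qquad(D_\nu,n_\nu,c_\nu)=(G_z,n_z,1/e).$$
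The classes $\Lambda$ and $D_\nu$ are pairwise orthogonal, with $\Lambda^2=1$ and $D_\nu^2=-c_\nu$. Define Hermitian forms $B_\nu$ by $\theta\cdot D_\nu=c_\nu B_\nu$. We claim that
\begin{equation}\label{rank}
\rk B_\nu\le rQ_\nu .
\end{equation}
Each $D_\nu$ lies over a single point $p_0$ of $\PP^2$, so $\rk B_\nu\le rQ_{p_0}$ by Lemma \ref{forms} (iii). Next, take a suitable small polydisc at a center $z$, and remove from it $\{t=0\}$ and the graphs. What remains maps to $\U$. It fibers over a punctured disc, the fiber being a disc minus $n_z+f_z$ points. A small loop around a graph of $C_1$ maps to a meridian of $C$. So Lemmas \ref{fibre} and \ref{forms} (iii) give $\rk B_z\le r(n_z+f_z-1)$. This proves \eqref{rank}.

Let $C_2$ be the strict transform of $C_1$ in $Y_2$. We claim that $\theta$ has degree zero on each component of the pull-back of $C_2$ to $Z$. For a component which dominates a component of $C$, this follows from Lemma \ref{forms} (ii) and the projection formula. Any other component lies over a point of $C_2$. Either this point lies over a smooth point $p_0$ of $C$, where $Q_{p_0}=0$, or it lies over $\Sigma$. In the second case only one graph passes through it, and the argument above gives rank zero.

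Since $d\Lambda\sim C_2+\sum n_\nu D_\nu$, we get $dB_0=\sum c_\nu n_\nu B_\nu$. Taking traces,
\begin{equation}\label{linear}
dq=\sum_\nu c_\nu n_\nu\tr B_\nu .
\end{equation}

\medskip

\noindent {\it Step 3. The inequality.}
Write
$$\theta_{uv}=\delta_{uv}\Lambda-\sum_\nu (B_\nu)_{uv}D_\nu+\theta'_{uv}.$$
The classes $\theta'_{uv}$ have type $(1,1)$ and are orthogonal to $\Lambda$ and to all the $D_\nu$. Also $\theta'_{vu}$ is the conjugate of $\theta'_{uv}$. By the Hodge index theorem, $(\sum\theta'_{uu})^2\le0$ and $\theta'_{uv}\cdot\theta'_{vu}\le0$. So Proposition \ref{trace} yields
$$\sum_\nu c_\nu\Big((\tr B_\nu)^2+r\tr(B_\nu^2)\Big)\le q^2+rq .$$
We omit the indices with $B_\nu=0$. For the others, \eqref{rank} gives $r\tr(B_\nu^2)\ge(\tr B_\nu)^2/Q_\nu$. Hence
$$\sum_\nu c_\nu\frac{(\tr B_\nu)^2}{\varphi(Q_\nu)}\le q(q+r).$$
Now \eqref{linear} and the Cauchy--Schwarz inequality imply
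$$d^2q^2\le q(q+r)\sum_\nu c_\nu n_\nu^2\,\varphi(Q_\nu).$$
This is \eqref{basiceq} if $q>0$. If $q=0$ there is nothing to prove.
\end{proof}

Taking $Y=\PP^2$ and using (a) and (b), we get the following.

\begin{cor}\label{plane}
For an irreducible, unitary, totally ramified local system one has
$$\varphi(Q)\le\sum_{Q_p\ne0}w_p\qquad\text{and}\qquad\varphi(Q)\le2\sum_pw_p\,\varphi(Q_p).$$
\end{cor}

In view of \eqref{weights}, the first inequality falls just short of bounding $Q$ independently of $d$. The next section supplies the missing margin.

\section{The Average Bound via Orbifold Euler Numbers}

Let $\Delta=\sum a_i\Delta_i$ be a $\Q$-divisor on a smooth projective surface $Y$, with $0\le a_i\le1$. Langer \cite{La} attaches a local orbifold Euler number $\eo(p;\Delta)$ to each singular point $p$ of the support of $\Delta$. The global number $\eo(Y,\Delta)$ is the integral, with respect to the topological Euler characteristic $\chi$, of the function equal to $1$ outside $\Delta$, to $1-a_i$ at the other points of $\Delta_i$, and to $\eo(p;\Delta)$ at the singular points. We need the following results, see \cite[Theorem 0.1, (0.2.3), Lemma 3.3, Theorem 9.4.2]{La}.

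\begin{thm}[Langer]\label{langer}
Assume that $(Y,\Delta)$ is log canonical.

\noindent (i) If a multiple of $K_Y+\Delta$ is effective, then $(K_Y+\Delta)^2\le3\,\eo(Y,\Delta)$.

\noindent (ii) $\eo(p;\Delta)\le(1-\frac12\operatorname{mult}_p\Delta)^2$.

\noindent (iii) $\eo(p;\Delta)=0$ at a normal crossing where one branch has coefficient $1$.

\noindent (iv) $\eo(p;\Delta)=1-2\alpha$ if, near $p$, the divisor $\Delta$ is $\alpha$ times an ordinary cusp and $0\le\alpha\le1/6$.
\end{thm}

Fix a rational number $M\ge6$ and put $\alpha=1/M$. Let $Y\to\PP^2$ be obtained by blowing up, as long as there is one, a point where the strict transform of $C$ has multiplicity greater than $M$. We keep the notation of Theorem \ref{basic}. Thus $m_k>M$ for all $k$, and $m_p\le M$ for all $p\in\Sigma$. Set
$$T(x)=\frac{5\alpha}{2}-\frac{1-\alpha/4}{1+x}.$$

\begin{prop}\label{param}
For an irreducible, unitary, totally ramified local system one has
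$$\Big(1-\frac\alpha4\Big)\varphi(Q)\ \le\ 1-\frac\alpha3+\frac1{d^2}\sum_{k=1}^Nm_k^2\,T(Q_k).$$
\end{prop}

\begin{proof}
Let $\Delta=\alpha C'+\Delta_0$, where $\Delta_0$ is the pull-back of a union of three general lines. The pair $(Y,\Delta)$ is log canonical, since $\alpha m_p\le1$ at the singular points of $C'$. The divisor $K_Y+\Delta$ is $\Q$-linearly equivalent to $\alpha C'+\sum E_k$, which is effective, and
$$(K_Y+\Delta)^2=\alpha^2d^2-\sum_k(\alpha m_k-1)^2 .$$
For $p\in\Sing C'$ put
$$\beta_p=\mu_p-1+\frac{1-\eo(p;\Delta)}{\alpha},$$
and put $\beta_p=0$ at the other points of $\Sigma$. We have $\chi(Y\setminus\Delta_0)=N$. The curve $C'$ meets $\Delta_0$ in $3d$ points, and $\chi(C')=-C'\cdot(C'+K_Y)+\sum\mu_p$. So
$$\chi(C'\setminus\Delta_0)=-d^2+\sum_km_k(m_k-1)+\sum_p\mu_p .$$
By Theorem \ref{langer} (iii) the points of $\Delta_0$ do not contribute to $\eo$, and we find
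$$\eo(Y,\Delta)=N+\alpha d^2-\alpha\sum_km_k(m_k-1)-\alpha\sum_p\beta_p .$$
After division by $3\alpha$, Theorem \ref{langer} (i) becomes
\begin{equation}\label{bmy}
\sum_p\beta_p+\sum_k\Big(\big(1-\tfrac\alpha3\big)m_k^2-\frac{m_k}3-\frac4{3\alpha}\Big)\le\big(1-\tfrac\alpha3\big)d^2 .
\end{equation}

We claim that, for every $p\in\Sigma$,
\begin{equation}\label{compare}
\big(1-\tfrac\alpha4\big)W_p\le\beta_p+\tfrac34\iota_p .
\end{equation}
If $p$ is a smooth point of $C'$, this follows from Theorem \ref{basic} (a). Let $p$ be singular. Theorem \ref{langer} (ii) gives
\begin{equation}\label{beta}
\beta_p\ge\kappa_p-\frac{\alpha m_p^2}4=\big(1-\tfrac\alpha4\big)\kappa_p-\frac\alpha4(m_p^2-\kappa_p).
\end{equation}
By \eqref{delta}, $\alpha(m_p^2-\kappa_p)\le\alpha m_p\le1$. Hence
\begin{equation}\label{beta2}
\beta_p\ge\big(1-\tfrac\alpha4\big)\kappa_p-\tfrac14 .
\end{equation}
If $p\in F$, then $\iota_p\ge1$, and \eqref{compare} follows from \eqref{beta2} and Theorem \ref{basic} (a). If $p\notin F$, we go through the three cases of Lemma \ref{local}.
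\begin{itemize}
\item In case (i), $W_p\le\kappa_p-1$ by Theorem \ref{basic} (c), and we use \eqref{beta2}.
\item In case (ii), $W_p\le\kappa_p$ and $m_p^2-\kappa_p\le0$, and we use \eqref{beta}.
\item In case (iii), $W_p\le\kappa_p=3$, while $\beta_p=3$ by Theorem \ref{langer} (iv).
\end{itemize}
This proves \eqref{compare}.

The divisor $\sum E_k-F$ is effective, so $\sum\iota_p=C'\cdot F\le\sum m_k$. Multiply \eqref{basiceq} by $1-\alpha/4$, and apply first \eqref{compare} and then \eqref{bmy}. We get
$$\big(1-\tfrac\alpha4\big)d^2\varphi(Q)\le\big(1-\tfrac\alpha3\big)d^2+\sum_k\left(\Big(\frac\alpha{12}-\frac{1-\alpha/4}{1+Q_k}\Big)m_k^2+\frac{13}{12}m_k+\frac4{3\alpha}\right).$$
Since $\alpha m_k>1$, both $m_k$ and $1/\alpha$ are at most $\alpha m_k^2$. As $\frac1{12}+\frac{13}{12}+\frac43=\frac52$, the $k$-th term is at most $m_k^2\,T(Q_k)$.
\end{proof}

We can now prove the main result.

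\begin{thm}\label{main}
Let $C$ be any reduced plane curve, and let $\LL$ be a totally ramified unitary local system of any rank on its complement. Then
$$h(\LL)\ \le\ 1152\sum_{p\in\Sing C}w_p\,h_p(\LL).$$
\end{thm}

\begin{proof}
Both sides are additive in $\LL$, so we may assume that $\LL$ is irreducible. Put $\bar Q=\sum w_pQ_p$. We have to show that $Q\le1152\,\bar Q$.

Suppose first that $\bar Q\le1/2$. Corollary \ref{plane}, together with \eqref{weights} and the concavity of $\varphi$, gives $\varphi(Q)\le2\varphi(\bar Q)$. This means that $Q(1-\bar Q)\le2\bar Q$, so $Q\le4\bar Q$.

Suppose now that $\bar Q>1/2$. We apply Proposition \ref{param} with $M=48\,\bar Q>24$. We claim that
\begin{equation}\label{T}
T(x)\le\tfrac{15}8\alpha^2x\qquad\text{for all }x\ge0 .
\end{equation}
Indeed, if $T(x)>0$, then $1+x>\frac25(M-\frac14)>\frac{19}2$. So
$$\frac{1-\alpha/4}{1+x}\ge\frac{95}{96}\cdot\frac{17}{19}\cdot\frac1x\ge\frac5{6x}.$$
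On the other hand $\frac5{6x}+\frac{15}8\alpha^2x\ge\frac52\alpha$, by the inequality of the arithmetic and geometric means. This proves \eqref{T}.

All the $m_k$ are at least $25$, so $m_k^2\le\frac{25}{24}m_k(m_k-1)$. By \eqref{delta}, the sum of the $m_k^2$ over the centers lying above a singular point $p$ of $C$ is at most $\frac{25}{24}d^2w_p$. Therefore
$$\frac1{d^2}\sum_km_k^2\,T(Q_k)\le\frac{15}8\cdot\frac{25}{24}\,\alpha^2\bar Q\le2\alpha^2\bar Q=\frac\alpha{24}.$$
Since $\varphi(Q)=1-1/(1+Q)$, Proposition \ref{param} now gives
$$\frac{1}{1+Q}\ge\frac{1-\alpha/4}{1+Q}\ge\frac\alpha3-\frac\alpha4-\frac\alpha{24}=\frac\alpha{24}.$$
Thus $1+Q\le24M=1152\,\bar Q$.
\end{proof}

In rank one the unitarity can be dropped, and the maximum can be used with a smaller constant.

\begin{thm}\label{rankone}
Let $\LL$ be any totally ramified local system of rank one on $\U$. Then the inequality of Theorem \ref{main} holds, and moreover
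$$h(\LL)\le68\max_p h_p(\LL).$$
\end{thm}

\begin{proof}
The set of rank one local systems $\LL'$ with $h(\LL')\ge h(\LL)$ is a finite union of subtori translated by torsion points, see \cite{A}, \cite{BW}. So the torsion points are Zariski dense in it. The conditions that $\LL'$ be totally ramified and that $h_p(\LL')\le h_p(\LL)$ for all $p\in\Sing C$ are Zariski open. Hence we may replace $\LL$ by a local system of finite order, which is unitary. The first claim is then Theorem \ref{main}.

Let $h_0=\max h_p(\LL)$. If $h_0=0$, then $h(\LL)=0$ by the first claim. Otherwise apply Proposition \ref{param} with $M=3(h_0+1)\ge6$. For all $k$ one has $T(Q_k)\le\frac52\alpha-3\alpha(1-\frac\alpha4)\le0$. So $(1-\frac\alpha4)\varphi(Q)\le1-\frac\alpha3$, which means that $Q\le12M-4=36h_0+32\le68h_0$.
\end{proof}

\section{Alexander Polynomials and Characteristic Varieties}

\subsection{Alexander Polynomials}
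Let $\ell$ be a general line, let $\U^a=\U\setminus\ell$, and let $\sigma$ be a unitary representation of $\pi_1(\U^a)$ of rank $r$. Let $\pi_1(\U^a)$ act on $\C[t^{\pm1}]$ in such a way that each meridian of $C$ acts by $t$. The {\it twisted Alexander polynomial} $\Delta_{C,\sigma}$ is here the order of the module
$$A(\sigma)=H_1(\U^a,\sigma\otimes\C[t^{\pm1}]),$$
see \cite{CF}, \cite{Li3}. Call $\lambda\in\C^*$ {\it trivial} if $\lambda\sigma(\gamma)$ has the eigenvalue $1$ for some meridian $\gamma$ of $C$. Let $\Delta^\circ_{C,\sigma}$ be the polynomial obtained from $\Delta_{C,\sigma}$ by deleting all the factors $t-\lambda$ with $\lambda$ trivial.

\begin{cor}\label{twisted}
For any reduced plane curve $C$ and any unitary representation $\sigma$ of rank $r$, one has
$$\deg\Delta^\circ_{C,\sigma}\le1152\,r\max_p\mu_p .$$
\end{cor}

\begin{proof}
We may assume that $\sigma$ is irreducible. The meridian of $\ell$ is central in $\pi_1(\U^a)$. So it acts on $\sigma$ by a scalar $\zeta$ with $|\zeta|=1$, and on $\sigma\otimes\C[t^{\pm1}]$ by $\zeta t^{-d}$. Central elements act trivially on group homology. Hence $A(\sigma)$ is killed by $t^d-\zeta$, and it is a semisimple torsion module.

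Let $\lambda$ be a root of $\Delta^\circ_{C,\sigma}$. Since $\lambda^d=\zeta$, the twist of $\sigma$ by $t=\lambda$ extends to a unitary local system $\LL_\lambda$ on $\U$, which is totally ramified. By the universal coefficient theorem, the multiplicity of $\lambda$ is at most $\dim H_1(\U^a,\LL_\lambda)$. This equals $\dim H^1(\U^a,\LL_\lambda)$ by duality and conjugation. It also equals $h(\LL_\lambda)$, by the Gysin sequence and the vanishing of $H^0(\ell\cap\U,\LL_\lambda)$.

Let $F_p$ be the Milnor fiber at a singular point $p$. Since $H^0(\U_p,\LL_\lambda)=0$, the Wang sequence identifies $H^1(\U_p,\LL_\lambda)$ with an eigenspace of the monodromy on $H^1(F_p,\sigma)$. Distinct values of $\lambda$ give distinct eigenvalues. As $F_p$ is a bouquet of $\mu_p$ circles, we get $\sum_\lambda h_p(\LL_\lambda)\le r\mu_p$. Now sum the inequality of Theorem \ref{main} over $\lambda$, and use \eqref{weights}.
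\end{proof}

For the trivial representation of rank one we get the usual Alexander polynomial $\Delta_C=(t-1)^{s-1}\Delta_C^\circ$, where $s$ is the number of irreducible components of $C$. Let $\Delta_p$ be the characteristic polynomial of the monodromy on $H^1(F_p,\C)$. Libgober's theorem \cite{Li1} implies that $\Delta^\circ_C$ divides the product of the $\Delta_p$.

\begin{cor}\label{classical}
For any reduced plane curve $C$ the following hold.

\noindent (i) $\deg\Delta_C\le s-1+1152\max_p\mu_p$.

\noindent (ii) $\Delta_C^\circ$ divides $(\operatorname{lcm}_p\Delta_p)^{68}$.

\noindent (iii) Any two roots of $\Delta_C^\circ$ are roots of one and the same $\Delta_p$.
\end{cor}

\begin{proof}
Claim (i) is a special case of Corollary \ref{twisted}. The proof of that corollary shows that the multiplicity of $\lambda\ne1$ in $\Delta_C$ is at most $h(\LL_\lambda)$, and that $h_p(\LL_\lambda)$ is at most its multiplicity in $\Delta_p$. So (ii) follows from Theorem \ref{rankone}. If $\lambda$ is a root of $\Delta^\circ_C$, then by Corollary \ref{plane} the points $p$ with $\Delta_p(\lambda)=0$ have total weight at least $1/2$. By \eqref{weights}, two such sets of points must meet, which gives (iii).
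\end{proof}

\subsection{Hypersurfaces of Any Dimension}
Let $V\subset\PP^{n+1}$ be a reduced hypersurface, with $n\ge1$. To treat an affine complement as in \cite{DM}, one includes the hyperplane at infinity in $V$. Let $C$ be the section of $V$ by a general plane. By Zariski's theorem, see \cite[Chapter 4]{Di}, the complements of $V$ and $C$ have the same fundamental group. The singularities of $C$ are the transversal singularities of $V$ along the $(n-1)$-dimensional components of $\Sing V$. So Theorem \ref{main} applies to $H^1(\PP^{n+1}\setminus V,\LL)$.

The results of \cite[\S3]{DM} compare the global and the local supports, that is, the characteristic varieties of lowest depth. In cohomological degree one we get a comparison in every depth.

\begin{cor}\label{charvar}
Let $\LL$ be any rank one local system on $\PP^{n+1}\setminus V$, and let $s_0$ be the number of components of $V$ around which its monodromy is trivial. Assume that
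$$\dim H^1(\PP^{n+1}\setminus V,\LL)>s_0+68\,i$$
for an integer $i\ge0$. Then $\dim H^1(\U_p,\LL)>i$ for the transversal local complement $\U_p$ at a general point of some $(n-1)$-dimensional component of $\Sing V$.
\end{cor}

\begin{proof}
We may replace $V$ by $C$. Let $C^+$ be the union of the components with non-trivial monodromy, and let $\U^+$ be its complement. Then $\LL$ extends to $\U^+$, and the Gysin sequence gives $h(\LL)\le\dim H^1(\U^+,\LL)+s_0$. The restriction maps $H^1(\U^+_p,\LL)\to H^1(\U_p,\LL)$ are injective, since $\pi_1(\U_p)\to\pi_1(\U_p^+)$ is onto. Now apply Theorem \ref{rankone} to $C^+$.
\end{proof}

\subsection{Some Examples}

\begin{example}
Let $C$ be the union of $s\ge3$ general members of a general pencil of curves of degree $k$. Its singularities are $k^2$ ordinary points of multiplicity $s$. Take an irreducible unitary local system of rank $r$ on the base of the pencil minus $s$ points, with no invariants at the punctures, and let $\LL$ be its pull-back. Then $Q\ge s-2$, and $Q_p=s-2$ at each base point. The number $W_p$ defined in the proof of Theorem \ref{basic} is $s^2\varphi(s-2)$. So $Q=s-2$, and \eqref{basiceq} is an equality. In particular the bound in Theorem \ref{main} has the right order of growth, both in the local dimensions and in the rank.

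The hypothesis on the meridians is needed. For the constant local system on the complement of $s$ general lines one has $h=s-1$, while $h_p=2$ at each singular point.
\end{example}

\begin{example}
For special classes of singularities, Corollary \ref{plane} gives better constants. Let $C$ have $c$ ordinary cusps, and otherwise only nodes. For $\LL$ irreducible, unitary and totally ramified, $Q_p=0$ at a node. So
$$c\ \ge\ \frac{d^2}{3}\cdot\frac{Q}{Q+1}.$$
In rank one, this is a lower bound of the shape expected by Kloosterman \cite[\S1]{K}. It is attained by sextics with $6$, $8$ and $9$ cusps. Langer's estimate $c\le\frac{125+\sqrt{73}}{432}d^2$, see \cite[\S11]{La} and \cite[\S2]{K}, then gives $h(\LL)<13\,r$.

The curve of degree $12$ with $39$ cusps in \cite{CL} has $\Delta_C=(t^2-t+1)^4$. It shows that the constant in Theorem \ref{main} cannot be smaller than $64/13$, and that the exponent in Corollary \ref{classical} (ii) cannot be smaller than $4$.
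\end{example}

\begin{example}
The theorem has no analogue in cohomological degree two. Let $k\ge2$, and let $V\subset\PP^3$ be the surface $\ell_1\cdots\ell_{2k}+g^2=0$, where the $\ell_i$ are general linear forms and $g$ is a general form of degree $k$. Its only singularities are nodes, at the points $\ell_i=\ell_l=g=0$ with $i\neq l$. Let $\LL$ have rank one and monodromy $-1$. All its local cohomology groups have dimension at most one.

Let $X$ be the double solid $w^2=\ell_1\cdots\ell_{2k}+g^2$. By duality, $H^2(\PP^3\setminus V,\LL)$ is the anti-invariant part of $H_4(X,\C)$, so it has dimension $b_4(X)-1$. Consider the surfaces $X_i=\{\ell_i=0,\ w=g\}$. At a node $p$ with $\ell_i=\ell_l=0$, the classes of $X_i$ and $X_l$ in $H_4(X,X\setminus p)$ are opposite and non-zero, and the classes of the other surfaces are zero. So in a homological relation among the $X_i$ all the coefficients are equal, and they vanish for reasons of degree. Hence $\dim H^2(\PP^3\setminus V,\LL)\ge2k-1$, which is unbounded.
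\end{example}

\begin{remark}
We do not know whether Theorem \ref{main} holds for all semisimple totally ramified local systems. Nor do we know whether $h(\LL)$ is bounded by an absolute constant for the totally ramified rank one systems that are not pulled back from a pencil.
\end{remark}

\end{document}
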